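\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\T}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Non-concentration in dispersing billiards]{Uniform Non-concentration of Eigenfunctions\\ in Dispersing Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a planar Sinai billiard with finite horizon, we prove that each nonempty open set carries a fixed fraction of the mass of every Dirichlet eigenfunction, and that every semiclassical measure has full support. In particular, eigenfunctions cannot concentrate on a periodic orbit or on any other proper closed invariant set. No hypothesis is made on grazing rays.

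As applications, we obtain observability of the Schr\"odinger equation from any open set, and a resolvent estimate with logarithmic loss outside strictly convex planar obstacles, without the no-eclipse condition.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of Results}
We describe three consequences before stating the general estimate. Remove from a flat two-torus finitely many disjoint closed convex scatterers, with smooth boundaries of strictly positive curvature, and call the complement $\Omega$. Assume that the horizon is finite: every straight line meets the interior of a scatterer. Let $\Delta$ be the Dirichlet Laplacian on $\Omega$, and let $\mathcal U\subset\Omega$ be open and nonempty. We prove that there is $c>0$ such that
\begin{equation}\label{eig}
-\Delta u=\lambda^2u,\quad \|u\|_{L^2(\Omega)}=1\quad\Longrightarrow\quad\int_{\mathcal U}|u|^2\,dx\ge c .
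\end{equation}

Second, the Schr\"odinger equation is observable from $\mathcal U$ in any time $T>0$:
\begin{equation}\label{obs}
\|u_0\|_{L^2(\Omega)}^2\le C\int_0^T\|e^{it\Delta}u_0\|_{L^2(\mathcal U)}^2\,dt .
\end{equation}

Third, let $R(\lambda)$ be the outgoing Dirichlet resolvent outside \emph{any} finite union of disjoint obstacles of the above kind in $\R^2$. Then for $\chi\in C_c^\infty(\R^2)$ and large real $\lambda$,
\begin{equation}\label{res}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C\lambda^{-1}(\log\lambda)^2 .
\end{equation}

For the general statement, put $P(h)=-h^2\Delta-1$.

\begin{main}
Let $A$ be a semiclassical pseudodifferential operator of order $0$, compactly supported in $\Omega$, whose principal symbol does not vanish identically on $S^*\Omega$. There are $C,h_0>0$ such that for $0<h<h_0$ and all $u\in H^2\cap H_0^1(\Omega)$,
\[
\|u\|\le C\|Au\|+C\frac{\log(1/h)}{h}\|P(h)u\| .
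\]
In particular, every semiclassical measure of Dirichlet eigenfunctions gives positive mass to every nonempty open subset of $S^*\Omega$.
\end{main}

\begin{remark}
Christianson \cite{Ch} showed that eigenfunctions have mass at least $c/\log\lambda$ outside a small neighbourhood of a semi-hyperbolic orbit which reflects transversally. That bound is local, and it allows all of the mass to reach the orbit in the limit. The Main Theorem uses the global dynamics to remove the logarithm, and it applies to arbitrary invariant sets.
\end{remark}

\begin{remark}
We do not treat infinite horizon or higher dimensions, and our constants are not explicit. Ergodicity alone is not enough for the conclusion, as the bouncing ball modes of Li and Zworski \cite{LZ} show.
\end{remark}

The billiard flow on $\Omega$ is ergodic by Sinai's theorem, so a density one sequence of eigenfunctions equidistributes \cite{ZZ}. The results that concern \emph{all} eigenfunctions of a chaotic system were obtained on manifolds without boundary. For Anosov flows, Anantharaman \cite{An} excluded concentration on a closed geodesic. Dyatlov and Jin \cite{DJ} proved the analogue of the Main Theorem on hyperbolic surfaces, using the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}, and Dyatlov, Jin and Nonnenmacher \cite{DJN} extended it to Anosov surfaces. To our knowledge, even concentration on a single periodic orbit had not been excluded for Sinai billiards.

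For open billiards, Ikawa \cite{Ik} and, in the plane without a pressure condition, Vacossin \cite{Va} obtained resonance-free strips. They assume the no-eclipse condition, which keeps trapped rays away from tangency. Without it, the general bound is the exponential one of Burq \cite{Bu1}.

Tangency is the difficulty. At a grazing ray the billiard map is discontinuous, its derivative is unbounded, and waves diffract. The sets to which one would apply \cite{BD} need not be uniformly porous. Moreover, a ray may graze again and again at a distance comparable to the Fresnel width $h^{1/2}$, where geometric optics fails.

We keep the strategy of \cite{DJ}, which plays gaps in the future against gaps in the past, and supply three new ingredients. The first is a dispersive estimate which holds through any number of diffractions. Let $U(t)=e^{ith\Delta/2}$. Tubes, and the phrase ``carried by'', are defined in \S\ref{prelim}.

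\begin{theorem}\label{disp}
For each small $d_1>0$ there are $c_1,c_2,\delta_0>0$ with the following property. Let $\phi,\phi'$ have norm at most $1$ and be carried by tubes of radius $h^{1/2-\delta_0}$, based at distance at least $d_1$ from $\partial\Omega$. Then for small $h$,
\[
|\langle U(c_1\log(1/h))\phi,\phi'\rangle|\le h^{c_2}.
\]
\end{theorem}

The second is an uncertainty principle which needs gaps only on average. A \emph{$4$-adic interval} is one of the form $4^j[i,i+1)$. For $F\in L^2(\R)$ and $n\ge1$, consider the $4$-adic intervals $I$ with $4^{-n}\le|I|<1$, equipped with the measure $\m=|F|^2dx$, and those with $1<|I|\le4^n$, equipped with $\m=|\hat F|^2d\xi$.

\begin{theorem}\label{fup}
Suppose that each of these intervals either is declared bad or is given a hole, that is, a subinterval $H(I)$ with $|H(I)|\ge\nu|I|$. Then
\[
n\|F\|^2\le4\sum_{I\ \mathrm{bad}}\m(I)+C_\nu\Big(\sum_{I\ \mathrm{not\ bad}}\m(H(I))+\|F\|^2\Big),
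\]
where $C_\nu$ depends only on $\nu$. The same holds for Hilbert-valued $F$.
\end{theorem}

That gaps at many scales force unique continuation is the idea of \cite{BD}. It is noted in \cite{BF} that finitely many scales, not necessarily consecutive, suffice.

The third ingredient, Proposition \ref{porous}, is classical. It says that the scales at which tangencies destroy the holes carry almost no entropy.

\subsection{Examples}
The Main Theorem applies to one disc of radius between $\sqrt3/4$ and $1/2$ on the unit hexagonal torus. It also applies to the unit square torus with discs of radii $0.4$ and $0.2$ centred at $(0,0)$ and $(1/2,1/2)$. By odd reflection, \eqref{eig} then holds in the planar domain $\Omega\cap(0,1/2)^2$. Adding a small scatterer tangent to a periodic ray gives a table with a grazing periodic orbit, and such tables are included.

\subsection{Organization}
In \S\ref{prelim} we collect facts about the billiard flow and wave packets, and in \S\ref{prop} we propagate packets through nearly grazing reflections. Theorems \ref{disp} and \ref{fup} are proved in \S\ref{pf1} and \S\ref{pf2}. The classical estimate is in \S\ref{geom}, the proof of the Main Theorem is in \S\ref{pfmain}, and the applications are in \S\ref{app}.

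\section{Preliminaries}\label{prelim}
Throughout, $L=\log(1/h)$ and $\beta=1/100$, and \emph{negligible} means $O(h^\infty)$. The exponent $\epsilon>0$ is smaller than all other exponents and is chosen last. We lift the table to the plane. Fix $d_1>0$ less than the distance between distinct scatterers, put $d_0=d_1/4$, and fix $0<d\ll d_0^2$. Constants may depend on these lengths.

\subsection{The billiard flow}
We refer to \cite[Chapters 3, 4]{CM} for the standard facts in this subsection.

All rays start at a point $q_0$ at distance at least $cd_0^2$ from $\partial\Omega$. The reflections cut a ray into segments numbered $0,1,\dots$. For $j\ge1$, let $q_j$ be the point of segment $j$ at distance $d_0$ from its beginning. It is also at distance at least $cd_0^2$ from $\partial\Omega$. Let $\sigma_j$ be the sine of the angle between segment $j$ and the boundary at its end. The \emph{clearance} $b_j$ is the minimum of $\sigma_j^2$ and the distance from segment $j$ to the scatterers on which it neither begins nor ends.

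Lines near segment $j$ have coordinates $z=(p,\theta)$, the signed distance from $q_j$ and the angle with the segment. We reverse the orientation at each reflection. The map $F_j$ from the $j$th chart to the next is smooth for $|z|\le cb_j$, and
\[
A_j:=DF_j(0)=\begin{pmatrix}1&d_0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2\kappa/\sigma_j&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix},
\]
where $\kappa$ is the curvature at the reflection and $t\asymp1$. All entries of $A_j$ are comparable to $1/\sigma_j$. Put $A_{j,i}=A_{i-1}\cdots A_j$.

A \emph{fan} is a family of rays $\Gamma(x)$ whose backward extensions pass through one point at distance $\asymp1$. The parameter $x$ is comparable to the angle. A \emph{front} is the family of $j$th segments of a subfamily with a common itinerary, and we measure its length by the angle. If $\varrho_j\asymp1$ is the radius of curvature of the front at the end of segment $j$, the expansion $J_j=|d\theta_j/d\theta_0|$ satisfies
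\begin{equation}\label{expand}
J_{j+1}/J_j=1+2\kappa\varrho_j/\sigma_j .
\end{equation}
Different fans through a ray give comparable values of $J_j$.

Near tangency, the deflection is a smooth function of the direction and of the square root of the depth to which the line penetrates the scatterer. This depth is comparable to $\sigma_j^2$. Hence
\begin{equation}\label{deriv}
\|A_{j,i}\|\asymp J_i/J_j\ge e^{c(i-j)},\qquad \|D^2F_j(z)\|\le C\|A_j\|/b_j\quad(|z|\le cb_j).
\end{equation}
Given $N$, the vector $A_{j,N}^{-1}(-1,1)$ is parallel to $(-t_j,1)$ for some $t_j\asymp1$, and it is contracted up to step $N$. Therefore
\begin{equation}\label{slope}
|A_{j,i}z|\le C\big(|z|+|p+t_j\theta|\,J_i/J_j\big),\qquad j\le i\le N.
\end{equation}

\begin{lemma}\label{count}
For a fan or front and $n\ge1$, there is a set $Z$ of at most $C^n$ parameters such that
\[
J_j(x)/b_j(x)\le C^n/\dist(x,Z),\qquad j<n .
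\]
It consists of the endpoints and the rays with a tangency on one of the first $n$ segments. The bound persists, with a larger $Z$, if $b_j$ also counts the distance to the lifts, lying ahead of $q_j$, of one marked point at distance at least $d_1/2$ from $\partial\Omega$.
\end{lemma}

\begin{proof}
A front crosses each of the finitely many one-step singularity curves at most once. So it splits into at most $C$ fronts at each step, which bounds $\#Z$. The same applies to the lines through a marked point.

Let $\rho=\dist(x,Z)$. We show inductively that the $j$th front contains, on each side of the ray $x$, an arc of length $c^j\rho J_j$ which is free of $Z$. The signed distance of a line from a point ahead of it varies along the front at a rate $\asymp1$. Hence such arcs force $b_j\ge c'c^j\rho J_j$. On a fixed fraction of these arcs, $\sigma_j$ changes by a bounded factor. By \eqref{expand}, this gives the arcs at step $j+1$.
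\end{proof}

\begin{lemma}\label{mix}
Let $V\subset S^*\Omega$ be open and nonempty, and let $\eta_0>0$. There is $\eta_1>0$ such that every front of length at least $\eta_0$ contains an arc of length $\eta_1$ with the following property. All its rays meet $V$ on the same segment, after at most $1/\eta_1$ reflections, and all their clearances up to and including that segment are at least $\eta_1$.
\end{lemma}

\begin{proof}
Fronts are unstable curves of uniformly bounded curvature. Normalized length on such curves equidistributes under the billiard map, uniformly when the length of the curve is bounded below \cite[Proposition 4.29 and Theorem 7.31]{CM}. So a proportion $c>0$ of the rays meets a fixed $V'\Subset V$ after a fixed number of reflections. By Lemma \ref{count}, one of these rays has clearances bounded below. Take a neighbourhood of it.
\end{proof}

\subsection{Wave packets}
Let $\omega(\theta)=(\cos\theta,\sin\theta)$. On $T^*\R^2$ we use the coordinates
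\[
\xi=k\omega,\qquad x=\tau\omega+p\omega^\perp,\qquad m=kp .
\]
We identify $f\in L^2(dk\,d\theta)$ isometrically with
\[
\mathcal Wf(x)=\frac1{2\pi h}\iint e^{ikx\cdot\omega(\theta)/h}f(k,\theta)\,k^{1/2}\,dk\,d\theta .
\]
Then $m$ is quantized by $\hat m=ih\partial_\theta$. For a linear function $\ell$ of $(p,\theta)$, we obtain $\hat\ell$ on replacing $p$ by $\hat m$. We always have $k=1+O(h^{3/5})$, so the difference between $p$ and $m$ is below every scale that we use.

The \emph{tube of radius $R$} based at a point of $S^*\Omega$ is the set
\[
|z|\le R,\qquad|\tau|\le2d+o(1),\qquad k=1+O(h^{3/5}),
\]
in coordinates centred at that point.

A \emph{packet} of waist $w\in[h^{1/2+\beta},h^{1/2}]$ is an $L^2$-normalized multiple of
\[
g\Big(\frac{k-k_0}{h^{2/3}},\frac{\theta-\theta_0}{h/w}\Big)e^{-i\varphi(k,\theta)/h},
\]
where $g$ is bounded in $C_c^\infty([-1,1]^2)$ and $\varphi$ is real and bounded in $C^\infty$. Its \emph{box} is the set
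\begin{gather*}
|k-k_0|\le Ch^{2/3},\qquad|\theta-\theta_0|\le Ch/w,\\
|\tau-\partial_k\varphi|\le h^{1/3-\epsilon},\qquad|m-\partial_\theta\varphi|\le h^{-\epsilon}w,
\end{gather*}
with a large absolute constant $C$. The free group $U_0(t)$ adds $tk^2/2$ to $\varphi$. So it maps packets to packets and moves their boxes by the free flow.

\begin{lemma}\label{nonstat}
A packet $\phi$ is negligible, with all derivatives, outside the projection of its box. Its spectral measure for $\hat\ell$ is negligible outside the range of $\ell$ on the box. The inner product of two packets with disjoint boxes is negligible.
\end{lemma}

\begin{proof}
Each quantity is an oscillatory integral with a smooth phase. Rescale the support of the amplitude to unit size. The cubic Taylor remainder of the phase is then $O(h^{1/2-3\beta})$ with all derivatives, and we absorb it in the amplitude. The hypothesis says that the gradient of the remaining quadratic polynomial is at least $ch^{-\epsilon}$ on a large ball. Diagonalize its quadratic part. One partial derivative is then at least $c'h^{-\epsilon}$ on twice the support, and so it dominates its own derivative on the support. Integrate by parts in that variable.
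\end{proof}

A function is \emph{carried by} a set $Y$ if, up to a negligible error, it is a superposition, of polynomially bounded total mass, of packets whose boxes lie in $Y$. We use three rules.

(R1) Fix a waist $w$ and a bounded \emph{slope} $t$. The packets with a fixed $g$ and with $\varphi=k\tau_0+m_0\theta-t\theta^2/2$ resolve the identity. Two lines in one of their boxes differ by a vector $z$ with
\begin{equation}\label{noise}
|z|\le Ch^{1-\epsilon}/w,\qquad|p+t\theta|\le Ch^{-\epsilon}w .
\end{equation}
So a function whose pairing is negligible with every packet whose box misses $Y$ is carried by the enlargement of $Y$ by \eqref{noise}. Its coefficients are bounded by its $L^2$ norm. Hence errors only add up when we expand $O(L)$ times in succession.

(R2) Let $\chi\in C_c^\infty$ and $|\ell|\asymp1$. Up to a negligible error, $\chi((\hat\ell-x)/\varsigma)$ is a superposition of phase space translations along $\ker\ell$, of length at most $h^{1-\epsilon}/\varsigma$. It therefore spreads a carrier by at most this amount. It also restricts the carrier to $|\ell-x|\le C\varsigma$, up to \eqref{noise}.

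(R3) By Taylor expansion, multiplication by a fixed smooth function preserves carriers. A pseudodifferential operator with symbol $1$ near a carrier acts as the identity, up to a negligible error.

\section{Propagation at the Boundary}\label{prop}
Let $\Phi^t$ be the billiard flow on $T^*\Omega$. We never propagate a packet whose box is cut by a tangent ray, so we need no diffractive parametrix. We do need reflection to be uniform down to very small angles.

\begin{lemma}\label{step}
There is $\eta>0$ with the following property. Let $\phi$ be a packet whose box $B$ lies at distance at least $c$ from $\partial\Omega$, and let $t_1$ be bounded. Suppose that one of the following holds.

\emph{(i)} No ray from $B$ meets $\partial\Omega$ up to time $t_1$.

\emph{(ii)} The rays from $B$ first meet $\partial\Omega$ on one scatterer. One of them does so at a point $y_0$ and a time $t_c\ge t_1-2d_0$, at an angle with sine $\sigma$, and all lines of $B$ pass within $\eta\sigma^2$ of $y_0$.

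Then for $0\le t\le t_1$, the function $U(t)\phi$ is negligible outside an $o(1)$ neighbourhood of the projection of $\Phi^tB$. If this projection is at distance at least $c$ from $\partial\Omega$, then $\langle U(t)\phi,\phi'\rangle$ is negligible for every packet $\phi'$ whose box misses $\Phi^tB$.
\end{lemma}

\begin{proof}
In case (i), $U_0(t)\phi$ is negligible on the scatterers by Lemma \ref{nonstat}. So it equals $U(t)\phi$ up to a negligible error, by Duhamel's formula.

In case (ii), the thickness of the box gives $\sigma^2\ge h^{1/2+\beta-\epsilon}$. Hence the extent of $B$ in $\theta$ and in $\tau$ is $o(\sigma)$. We write the reflected wave in the classical Kirchhoff form, as in \cite{MT}.

Let $y(\psi)$ be the point of the scatterer with outer normal $\omega(\psi)$, and let $y_0=y(\psi_0)$. For $\theta'=\theta+2\alpha$ with $0<\alpha<\pi$, put $\psi=\theta+\alpha+\pi/2$. Then $\omega(\theta')-\omega(\theta)=2\sin\alpha\,\omega(\psi)$. Define
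\begin{gather*}
S(\theta',\theta)=(\omega(\theta')-\omega(\theta))\cdot y(\psi),\\
\mathcal Rf(k,\theta')=\int e^{-ikS(\theta',\theta)/h}\,a(k,\theta',\theta)f(k,\theta)\,d\theta .
\end{gather*}
The function $S$ is smooth up to $\alpha=0$ and $\alpha=\pi$. We have
\[
\partial_\theta S=-y(\psi)\cdot\omega^\perp(\theta),\qquad\partial_{\theta'}S=y(\psi)\cdot\omega^\perp(\theta'),
\]
so $kS$ generates the law of reflection.

The sum $U_0(t)(\phi+\mathcal R\phi)$ is negligible at $y(\psi_1)$ provided that
\begin{equation}\label{bc}
\int e^{ik(\omega(\theta')-\omega(\theta))\cdot(y(\psi_1)-y(\psi))/h}\,a\,d\theta'=-1+O(h^\infty).
\end{equation}
By strict convexity, the phase is $-k\sin\alpha\,(\psi-\psi_1)^2\varrho(\psi,\psi_1)/h$, with $\varrho$ smooth and positive. Rescale $\theta-\theta_0$, $\psi-\psi_0$ and $\psi_1-\psi_0$ by $\sigma$. The phase becomes $\sigma^3/h$ times a function which is bounded in $C^\infty$ and has a uniformly nondegenerate critical point at $\psi=\psi_1$, with critical value $0$.

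Since $h/\sigma^3\le h^{1/5}$, stationary phase lets us solve \eqref{bc} order by order for $|\theta-\theta_0|,|\psi_1-\psi_0|\le c\sigma$. The resulting $a$ is a fixed power of $h$ and $\sigma$ times a function which is bounded in $C_c^\infty$ in the rescaled variables.

The amplitude $a$ thus varies slowly on the support of any packet. The proof of Lemma \ref{nonstat}, in the variables $(k,\theta,\theta')$, shows that $\langle\mathcal R\phi,\phi'\rangle$ is negligible unless the box of $\phi'$ meets the reflection of $B$.

Expand $\mathcal R\phi$ by (R1), with origin $y_0$, slope $0$ and waist $h^{1/2+\beta}$. We find that it is carried by rays which pass within $C\eta\sigma^2$ of $y_0$. Their direction is within $C\eta\sigma$ of that of the reflected ray, and they pass $y_0$ at a time within $C\eta\sigma$ of $t_c$.

Choose $c'\ll c$ and then $\eta\ll c'$. By Lemma \ref{nonstat}:
\begin{itemize}
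\item for $|t-t_c|\le2c'\sigma$, both waves are negligible on $\partial\Omega$ outside the arc where \eqref{bc} holds;
\item for $c'\sigma\le t-t_c\le2c'\sigma$, the incident wave is inside the scatterer, and for $c'\sigma\le t_c-t\le2c'\sigma$ the reflected wave is;
\item for $t\le t_c-c'\sigma$ the incident wave is negligible on all scatterers, and for $t_c+c'\sigma\le t\le t_1$ the reflected wave is.
\end{itemize}
Switch the reflected wave on, and the incident wave off, while each is inside the scatterer. The sum solves the Dirichlet problem up to negligible errors, so it is $U(t)\phi$. Both conclusions follow.
\end{proof}

\begin{proposition}\label{shadow}
Fix a ray and $N\le CL$. Let $r\ge h^{1/2+\beta}$ and $R\ge\max(r,h/r)$, put $s_j=R+rJ_j$, and assume
\begin{equation}\label{cond}
\sum_{j\le N}\frac{s_j^2}{rJ_jb_j}\le h^{4\epsilon}.
\end{equation}
Let $\|\phi\|\le1$, and suppose that $\phi$ is carried by the points of a tube about the start of the ray for which $|A_{0,j}z|\le s_j$ for all $j\le N$.

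Then, for times $t$ on segment $N$, the function $U(t)\phi$ is negligible at distance more than $3d$ from the position of the ray. If that position is at least $d_1/2$ from $\partial\Omega$, then $U(t)\phi$ is carried by the tube of radius $Ch^{-2\epsilon}s_N$ about it.
\end{proposition}

\begin{proof}
At each $q_j$, expand by (R1) with waist $\min(r,h^{1/2})$ and the slope $t_j$ of \eqref{slope}. As long as Lemma \ref{step} applies, the state is carried by the endpoints of sequences
\[
z_{j+1}=F_j(z_j)+e_{j+1},
\]
where the $e_j$ obey \eqref{noise}. By \eqref{slope}, $|A_{j,i}e_j|\le Ch^{-\epsilon}s_i$.

Suppose that $|z_j|\le h^{-2\epsilon}s_j$ for $j<i$. Then \eqref{cond} gives $|z_j|\le h^{2\epsilon}b_j$, so Lemma \ref{step} applies at these steps. By \eqref{deriv} and \eqref{cond},
\[
|z_i|\le s_i+CLh^{-\epsilon}s_i+C\sum_{j<i}\frac{J_i}{J_j}\frac{|z_j|^2}{b_j}\le CLh^{-\epsilon}s_i+CrJ_i\le h^{-2\epsilon}s_i .
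\]
This closes the induction. At each step, $k$ changes by $O(h^{2/3})$ and the offset $\tau$ changes by $O(h^{2\epsilon})$, so the state stays in a tube. One more application of Lemma \ref{step} finishes the proof.
\end{proof}

\section{The Proof of Theorem \ref{disp}}\label{pf1}
\subsection{Motivation}
At the Fresnel scale, a grazed scatterer acts like a knife edge. The transmitted wave is obtained by a half-line projection, which is a Riesz projection in the unstable coordinate. As in \cite{Ch}, we conjugate by a small power $s$ of a weight. Hyperbolicity then gains $e^{-cs}$ per step, while each edge costs only $e^{Cs^2}$. The wave reflected at an edge is spread out at once, and we dispose of it by counting.

\begin{lemma}\label{riesz}
Let $\Pi$ be the projection of $L^2(\R)$ onto a half-line of frequencies, and let $W(y)=(|y-x|+\varsigma)^{-s}$. For $|s|\le1/4$ we have $\|W\Pi W^{-1}\|\le1+Cs^2$, uniformly in $x\in\R$ and $\varsigma>0$.
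\end{lemma}

\begin{proof}
The weights $(|y-x|+\varsigma)^{2s}$ with $|s|\le1/3$ are uniformly in the Muckenhoupt class $A_2$. By \cite{HMW}, $W\Pi W^{-1}$ is bounded and holomorphic in $|\operatorname{Re}s|<1/3$. So it equals $\Pi+sK+O(s^2)$ with $\|K\|\le C$. Since it is idempotent, $\Pi K\Pi=0$. For a unit vector $f$ we get
\[
\|(\Pi+sK)f\|^2\le\|\Pi f\|^2+C|s|\,\|\Pi f\|\,\|(1-\Pi)f\|+Cs^2\le1+C's^2.\qedhere
\]
\end{proof}

Put $T=c_1L$, $w=h^{1/2+\beta}$ and $R=h^{1/2-\beta}$. We shall take $\delta_0\ll c_1\ll\beta$.

\subsection{Step 1: The transmitted wave}
Follow the axis of the tube of $\phi$, with one change to the law of motion. Whenever the ray misses or enters a scatterer by less than $h^{20\beta}$, let it go straight on, and call this event an \emph{edge}.

To the points $q_j$, add the points at distance $d_0$ before and after each edge. Also add the position at time $T$, if it is at least $d_1/2$ from $\partial\Omega$. We keep the notation $q_j,F_j,A_{j,i},J_j$ for this finer subdivision, in which $F_j$ is free flight across an edge. Since the horizon is finite, a true reflection occurs in every time interval of some fixed length. So $\|A_{j,i}\|\asymp J_i/J_j\ge ce^{c(i-j)}$ still holds.

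We stop at time $T$, or earlier at the first $q_j$ with $J_j\ge h^{-3\beta}$. In all cases $J_j\le Ch^{-13\beta}$.

Let $\phi_0=\phi$. If step $j$ is not an edge, let $\phi_{j+1}$ be the evolution of $\phi_j$ to the next point. At an edge, the depth of a line is $\pm(\ell-x_*)+O(|z|^2)$, where $\ell=p+d_0\theta$. Use a partition of unity to write
\[
\phi_j=\Pi_j\phi_j+\sum_x\psi_{j,x},\qquad\psi_{j,x}=\chi((\hat\ell-x)/w)\phi_j,\quad x\in w\mathbb Z .
\]
Here $\Pi_j$ is a monotone function of $\hat\ell$ with values in $[0,1]$. It collects the terms of the partition which miss the scatterer by at least $h^{-3\epsilon}w$, and the sum contains the others. Let $\phi_{j+1}$ be the evolution of $\Pi_j\phi_j$. This evolution is free, by Lemma \ref{step}(i) applied to packets of waist $w$ and slope $d_0$.

We claim that $\phi_j$ is carried by the set
\begin{equation}\label{strip}
|z|\le h^{-2\epsilon}RJ_j,\qquad\dist\big(z,\R A_{0,j}(1,1)\big)\le h^{-2\epsilon}R .
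\end{equation}
Indeed, before we stop, $|z|\le h^{1/2-5\beta}$, and the clearance is at least $ch^{20\beta}$ except at edges. So Lemma \ref{step} applies, and \eqref{deriv} gives
\begin{equation}\label{linear}
|F_j(z)-A_jz|\le Ch^{1-40\beta}\ll w .
\end{equation}
By (R1) and (R2), each step adds an error of size $O(h^{-\epsilon}R)$. Split this error into a multiple of $A_{0,j}(1,1)$ and a contracted vector, and sum over the steps. This gives \eqref{strip}.

\subsection{Step 2: The weighted estimate}
Let $q_n$ be any point that we reach, and let $\ell=p+t\theta$ with $t\asymp1$. We claim that for $0<s\le1/4$, $\varsigma\ge h^{-3\epsilon}wJ_n$ and every $x$,
\begin{equation}\label{spread}
\|1_{|\hat\ell-x|\le\varsigma}\,\phi_n\|\le Ce^{Cs^2T}\Big(\frac{\varsigma}{J_nh^{1/2+\delta_0}}\Big)^s+O(h^\infty).
\end{equation}

Put $\ell_j=\ell\circ A_{j,n}$. Its coefficients are positive and comparable to $J_n/J_j$. Let $W_j=(|\hat\ell_j-x|+\varsigma)^{-s}$.

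The function $\phi$ is supported, up to a negligible error, in a $\theta$-interval of length $Ch^{1/2-\delta_0}$. So its spectral measure for $\hat\ell_0$ has density at most $C(J_nh^{1/2+\delta_0})^{-1}$. Hence
\[
\|W_0\phi_0\|\le C(J_nh^{1/2+\delta_0})^{-s}.
\]

The operator $\Pi_j$ is an average of half-line spectral projections of a linear observable. Such a projection either commutes with $\hat\ell_j$ or, in the spectral representation of $\hat\ell_j$, is conjugate by a unimodular function to the operator $\Pi$ of Lemma \ref{riesz}. Therefore
\[
\|W_j\Pi_j\phi_j\|\le(1+Cs^2)\|W_j\phi_j\| .
\]

Next let $G$ be the evolution over step $j$, acting on $f=\phi_j$. At an edge, let $G$ be the free evolution, acting on $f=\Pi_j\phi_j$. Split $f=\sum f_i$ by smooth cutoffs to $|\hat\ell_j-i\varsigma'|\le\varsigma'$, where $\varsigma'=h^{-2\epsilon}wJ_n$. Use packets of waist $w$, with the slopes of $\ell_j$ before the step and of $\ell_{j+1}$ after it. By Lemma \ref{step} and \eqref{linear}, $Gf_i$ has its $\hat\ell_{j+1}$-spectrum within $C\varsigma'$ of $i\varsigma'$, up to a negligible error.

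On these intervals the weight is constant up to a factor $1+O(h^\epsilon)$. The intervals have bounded overlap, and $G$ is unitary. Hence
\[
\|W_{j+1}Gf-GW_jf\|\le Ch^\epsilon\|W_jf\|+O(h^\infty).
\]
Multiplying these bounds over $n\le CT$ steps gives \eqref{spread}.

\subsection{Step 3: The waves that have spread}
Consider first the pieces $\psi_{j,x}$ at an edge. By \eqref{spread} with $s=1/4$, each has norm at most $C^Th^{\beta/5}$.

Let $\Gamma$ be a fan through the reference line at $q_j$, parametrized by $x=\ell$, and let its rays follow the true billiard law. Apply Lemma \ref{count} to $\Gamma$, for all segments up to time $T$. As marked point take the point $y'$ at distance $d_1/4$ ahead of the base of the tube of $\phi'$, on its axis.

At most $C^Th^{-\beta/20}$ of the values $x$ lie within $h^{-\beta/20}w$ of $Z$. The corresponding pieces have total norm at most $C^Th^{\beta/10}$, and we discard them.

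Every other piece lies on the reflecting side, at a depth $\asymp\sigma^2$ with $h^{-\beta/20}w\lesssim\sigma^2\lesssim h^{20\beta}$. It is carried by
\[
|z|\le Ch^{1/2-5\beta},\qquad|\ell-x|\le h^{-2\epsilon}w ,
\]
and Lemma \ref{step}(ii) applies to its packets. On this set the deflection varies by at most $Ch^{-2\epsilon}w/\sigma$, which is larger than $h^{1/2-5\beta}$. So after the reflection, the piece is carried by the tube of radius $r=h^{-3\epsilon}w/\sigma$ about $\Gamma(x)$.

If time $T$ falls within this step, the piece is then near $\partial\Omega$, and its pairing with $\phi'$ is negligible. Otherwise, note that along $\Gamma(x)$, Lemma \ref{count} gives
\[
wJ_i/b_i\le C^Th^{\beta/20},\qquad J_1\asymp1/\sigma .
\]
For small $c_1$, Proposition \ref{shadow} therefore applies from the reflection up to time $T$, with both radii equal to $Cr$.

Suppose that the pairing with $\phi'$ at time $T$ were not negligible. Then the two tubes would meet. Since $r\ge h^{1/2-\delta_0}$, the current segment of $\Gamma(x)$ would pass within $Ch^{-2\epsilon}s_N$ of $y'$. This contradicts \eqref{cond}, because $b_N$ counts the distance to $y'$.

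The same argument disposes of $\phi_n$ if we stop before time $T$, with $J_n\ge h^{-3\beta}$. Cut $\phi_n$ by $\ell=p+\theta$ into pieces of width $\varsigma=h^{-3\epsilon}wJ_n$. By \eqref{spread}, each has norm at most $C^Th^{\beta/5}$. By \eqref{strip}, each is carried by a tube of radius $C\varsigma$ about a ray of the fan tangent to $A_{0,n}(1,1)$. Discard those within $h^{-\beta/20}\varsigma$ of $Z$, and apply Proposition \ref{shadow} to the others.

Since $U(t)$ is unitary, all the pieces in this step together contribute at most $C^Th^{\beta/10}$ to $\langle U(T)\phi,\phi'\rangle$.

\subsection{Step 4: The wave that remains}
Suppose that the transmitted wave is followed up to time $T$. Its pairing with $\phi'$ is negligible unless the reference ray is then near the tube of $\phi'$. In that case its position is one of the points $q_n$, and $J_n\ge ce^{cT}$. Apply \eqref{spread} with $\varsigma=\max(h^{-3\epsilon}wJ_n,Ch^{1/2-\delta_0})$ to get
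\[
|\langle\phi_n,\phi'\rangle|\le Ce^{Cs^2T}\max\big(h^{\beta/2},\,e^{-cT}h^{-2\delta_0}\big)^s+O(h^\infty).
\]
Choose $s$ with $Cs<c/2$. Then choose $c_1$ small, and finally $\delta_0\ll c_1$. This bound and that of Step 3 are then positive powers of $h$. \qed

\section{The Proof of Theorem \ref{fup}}\label{pf2}
We use Beurling's gap theorem \cite[Chapter VII.A]{Ko}. Suppose that an integrable function vanishes on disjoint intervals $(a_l,a_l')\subset(0,\infty)$ with $\sum(a_l'/a_l-1)^2=\infty$, and that its Fourier transform vanishes on an interval. Then the function is zero.

Fix a normalized Gaussian $g$, and choose $M$ so that $|g|^2$ and $|\hat g|^2$ each have mass at most $1/8$ outside $[-M,M]$. Let $\mathcal E$ be the finite set of open intervals of length $\nu/2$ in $[-M-2,M+2]$ with endpoints in $(\nu/4)\mathbb Z$. A \emph{configuration} consists of
\begin{itemize}
\item an interval $H_0\in\mathcal E$;
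\item a set $\Lambda\subset\{1,2,\dots\}$ with $\#(\Lambda\cap[1,l])\ge l/2$ for all $l$;
\item intervals $H_l\in4^l\mathcal E$ for $l\in\Lambda$.
\end{itemize}
The configurations form a compact subset of a product of finite sets.

For each configuration, the functions in $C_c^\infty(H_0)$, together with those whose Fourier transform is in some $C_c^\infty(H_l)$, span a dense subspace of the Schwartz space. To see this, take a tempered distribution which annihilates them. Convolve first it and then its Fourier transform with narrow bumps. The result is a Schwartz function which vanishes on an interval. Its Fourier transform vanishes on infinitely many intervals whose length is comparable to their distance from $0$. By Beurling's theorem it is zero. Letting the bumps shrink shows that the distribution is zero.

Fix a Schwartz seminorm $\|\cdot\|_*$ of high order and a small $\eta>0$. By density and compactness, there are $N$ and a finite list of decompositions
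\begin{equation}\label{decomp}
g=g_0+\sum_{l\in\Lambda,\ l\le N}g_l+e,\qquad \operatorname{supp}g_0\subset H_0,\quad\operatorname{supp}\hat g_l\subset H_l,\quad\|e\|_*\le\eta,
\end{equation}
one of which serves for any given configuration. They depend only on the first $N$ levels of the configuration.

Fix $1\le j\le n-N$, and rescale so that the spatial intervals of length $4^{-j}$ have length $1$. Say that a frequency $\xi$ \emph{fails at $j$} if, for some $l\le N$, more than half of the first $l$ intervals above unit length which contain $\xi$ are bad. With $g_{x,\xi}(y)=e^{i\xi y}g(y-x)$, we have
\[
\|F\|^2=\frac1{2\pi}\iint|\langle F,g_{x,\xi}\rangle|^2\,dx\,d\xi .
\]
The marginals of the integrand are $|F|^2*|g|^2$ and $|\hat F|^2*|\hat g|^2$.

Consider the points $(x,\xi)$ for which all of $[x-M,x+M]$ lies in bad unit intervals, or all of $[\xi-M,\xi+M]$ fails. They contribute at most
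\[
B_j+B_j'+\tfrac14\|F\|^2,
\]
where $B_j$ is the mass of the bad spatial intervals at this scale, and $B_j'$ is the mass of the frequencies that fail at $j$.

At every other point, the holes near $x$ and $\xi$ contain the translates of the first $N$ levels of a configuration. There we use \eqref{decomp}. By Schur's test, any measurable family $f^{x,\xi}$ of Schwartz functions satisfies
\[
\iint|\langle F,(f^{x,\xi})_{x,\xi}\rangle|^2\,dx\,d\xi\le C\sup\|f^{x,\xi}\|_*^2\,\|F\|^2 .
\]
The terms $g_0$ and $g_l$ see only the restrictions of $F$ and $\hat F$ to the holes. With $\eta$ small, we obtain
\[
\tfrac12\|F\|^2\le B_j+B_j'+C_\nu\sum\m(H(I)),
\]
where the sum is over the spatial intervals of length $4^{-j}$ and the frequency intervals of lengths $4^{j+1},\dots,4^{j+N}$.

A greedy covering by disjoint blocks of scales shows that the number of $j$ at which $\xi$ fails is at most twice the number of bad intervals containing $\xi$. Summing over $j$ proves the theorem. The inequality is quadratic in $F$, so the Hilbert-valued case follows by summing over components. \qed

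\section{Geometry of the Wave Fronts}\label{geom}
Fix a nonempty open set $V\subset S^*\Omega$, a fan $\Gamma$, and a $4$-adic grid for its parameter, with any unit of length. Call an interval $I$ of the grid \emph{$\nu$-open} if it contains an interval $H$ with $|H|\ge\nu|I|$ for which there is $N$ with the following properties. For each $x$ in the triple $3H$, segment $N$ of $\Gamma(x)$ meets $V$, and
\begin{equation}\label{open}
|H|J_N(x)\ge\nu,\qquad|H|J_j(x)/b_j(x)\le1/\nu\quad(j\le N).
\end{equation}
A $\nu$-open interval is $\nu'$-open for every $\nu'<\nu$.

Without tangencies, every interval would be open. The next result says that in the intervals which are not open, any measure has a hole of its own.

\begin{proposition}\label{porous}
For each $\eta>0$ there is $\nu>0$ with the following property. Let $h$ be small, let $\Gamma$ be any fan, and let $\m$ be an absolutely continuous probability measure on its parameters. Then
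\[
\sum_I\m(\text{lightest quarter of }I)\le\eta L,
\]
where the sum is over the intervals with $h^{2/3}\le|I|\le h^{1/3}$ that are not $\nu$-open.
\end{proposition}

\begin{proof}
Rays with an exact tangency have measure zero, and we ignore them. Fix a large $D$, and call a reflection \emph{shallow} if $\sigma_j\le e^{-D}$.

\emph{The code of a ray.} Consider the steps $j$ with $J_j\le1/h$. For each of them, record whether the reflection is shallow. If it is, record also which scatterer is hit, relative to the previous one, the side on which it is grazed, and the integer
\[
l_j=\big\lfloor\min(\log(1/\sigma_j),L)^3\big\rfloor .
\]
This is a coarse version of the usual homogeneity strips \cite{CM}.

There are at most $CL$ steps, and $\sum l_j^{1/3}\le3L$ by \eqref{expand}. So for any $s>0$, the number of codes is at most
\[
CL\,e^{3sL}\Big(1+C\sum_{l\ge D^3-1}e^{-sl^{1/3}}\Big)^{CL}.
\]
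Choosing $s$ small and then $D$ large makes this at most $e^{\eta L}$.

\emph{Two distant rays with the same code make $I$ open.} Suppose that $x,x'\in I$ have the same code and that $|x-x'|\ge|I|/2$. Let $\eta_0\ll e^{-4D}$, and let $\lambda_j$ be the length of the $j$th front of $[x,x']$. We show by induction that, as long as $\lambda_j\le\eta_0$, all rays of $[x,x']$ hit the same scatterer next, and that $\log J_{j+1}$ has oscillation at most $C_D$ on $[x,x']$.

By induction $J_j\le C\lambda_j/|I|\le1/h$, so step $j$ is part of the code. If the two end rays have shallow reflections, they hit the same scatterer on the same side, by the code. If neither does, they hit the same scatterer because $\lambda_j\ll e^{-2D}$. Signed distances are monotone along a front. So the intermediate rays hit that scatterer too, and miss every earlier one.

The angle of incidence is also monotone along the front, and $\sigma_j^2$ has oscillation at most $C\lambda_j$. In the shallow case this oscillation is comparable to $\lambda_j\ge ch^{2/3}$, so the minimum in the definition of $l_j$ is not $L$. Let $\sigma=\min\sigma_j$ on $[x,x']$.
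\begin{itemize}
\item If $\sigma\ge\lambda_j^{1/4}$, then $\log\sigma_j$ has oscillation at most $C\lambda_j^{1/2}$.
\item Otherwise the reflections are shallow. Equality of the $l_j$ then bounds the oscillation by $C/\log^2\sigma\le C'/\log^2\lambda_j$.
\end{itemize}

The point of reflection varies by at most $C\lambda_{j+1}$, and hence so do $\kappa$ and $\sigma_j$. The radius $\varrho_{j+1}$ equals the length of the next flight plus $\varrho_j\sigma_j/(\sigma_j+2\kappa\varrho_j)$. This recursion is a uniform contraction in $\varrho_j$, so $\varrho_j$ also has oscillation at most $C\lambda_{j+1}$. The $\lambda_j$ increase geometrically, so all of these oscillations have a bounded sum. By \eqref{expand}, the induction closes.

Let $N_0$ be the first index with $\lambda_{N_0}>\eta_0$. On the middle third of $[x,x']$ we have $b_j\ge c\lambda_j\asymp|I|J_j$ for $j<N_0$, since the whole front is free of tangencies. The $N_0$th front of this middle third has length at least $c_D$. Apply Lemma \ref{mix} to it, and pull the resulting arc back, using the bounded distortion. This shows that $I$ is $\nu$-open, for a $\nu$ which depends only on $D$ and $V$.

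\emph{Entropy.} Let $I$ be an interval that is not $\nu$-open, and let $q_I\m(I)$ be the mass of its lightest quarter. The rays of $I$ with a given code miss its first or its last quarter. So the distribution of the quarter, given $I$ and the code, has relative entropy at least $-\log(1-q_I)\ge q_I$ with respect to its distribution given $I$ alone.

By the chain rule for mutual information, $\sum_Iq_I\m(I)$ is at most the entropy of the code. This is at most $\eta L$.
\end{proof}

\section{Proof of the Main Theorem}\label{pfmain}
Suppose that the estimate fails. Then along a sequence $h\to0$ there are functions $u$ with
\[
\|u\|=1,\qquad\|Au\|\to0,\qquad\|P(h)u\|=o(h/L).
\]
By ellipticity, we may assume that $A$ is self-adjoint and that its symbol is $1$ near a point of $S^*\Omega$. By Duhamel's formula, uniformly for $|t|\le CL$,
\begin{equation}\label{stationary}
U(t)u=e^{-it/2h}u+o(1),\qquad\|AU(t)u\|=o(1).
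\end{equation}

Every glancing point of $\partial\Omega$ is diffractive. It is known that in this case the semiclassical measures of Dirichlet quasimodes with error $o(h)$ give no mass to the boundary \cite{GL,BG,Bu2}. So we may fix $d_1$ such that, for small $h$, the mass of $u$ within $2d_1$ of $\partial\Omega$ is at most $1/20$.

Decreasing $d_1$ and $d$, choose an open set $V\subset S^*\Omega$ at distance at least $2d_1$ from the boundary, such that the symbol of $A$ is $1$ within $10d$ of $V$. Take $c_1,c_2,\delta_0$ from Theorem \ref{disp}, and let $0<\delta\ll\min(c_2,\delta_0,\beta)$.

\subsection{Cells}
Choose cutoffs $\chi_\iota$, supported in discs of radius $d$, with $\sum\chi_\iota^2\le1$ and with equality at distance at least $2d_1$ from $\partial\Omega$. Let $\chi\in C_c^\infty(\R)$ be real with $\sum_i\chi(\cdot-i)^2=1$. Let $\chi_0\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$. Put $R\asymp h^{1/2-5\delta}$, with $2\pi/R$ an integer.

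A \emph{cell} $B$ consists of an index $\iota$ and a line $(m_B,\theta_B)\in(R\mathbb Z)^2$ with $|m_B|\le2d$, in coordinates centred at the corresponding disc. Its central ray starts at the point of this line nearest to the centre. Define
\[
\T_Bu=\chi\Big(\frac{\hat m-m_B}R\Big)\chi\Big(\frac{\theta-\theta_B}R\Big)\chi_0\Big(\frac{k-1}{h^{2/3}}\Big)\mathcal W^{-1}(\chi_\iota u).
\]
Then $\sum\T_B^*\T_B\le1$. Since $P(h)\chi_\iota u=O(h)$, we have $\sum\|\T_Bu\|^2\ge0.9$ for small $h$. By Lemma \ref{nonstat} and (R1)--(R3), the range of $\T_B^*$ is carried by the tube of radius $CR$ about the central ray.

Let $n_B$ be the first index at which the central ray has $J_{n_B}\ge h^{-10\delta}$. Then $n_B\le C\delta L$. Call $B$ \emph{regular} if
\[
b_j\ge h^{1/2-30\delta}\qquad\text{for all }j<n_B .
\]

\subsection{Regular cells carry no mass}
We claim that
\begin{equation}\label{regular}
\sum_{B\ \mathrm{regular}}\|\T_Bu\|^2\to0 .
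\end{equation}

Let $B$ be regular, and measure $(p,\theta)$ from its central ray. Let $\ell=p+t\theta$, where $t=t_0$ is the slope in \eqref{slope} for $N=n_B$. Regularity gives $R\sum_{j<n_B}J_j/b_j\ll h^{10\delta}$.

By \eqref{deriv} and induction on $j$, a ray which starts within $CR$ of the central ray has comparable values of $b_j$ for $j<n_B$. Also, its linearization $A'_{0,j}$ differs from $A_{0,j}$ by at most $h^{10\delta}J_j$ for $j\le n_B$. Since $J_{n_B}\ge h^{-10\delta}$, it follows that for \emph{all} $j$,
\begin{equation}\label{parallel}
|A'_{0,j}z|\le C|z|+C\big(h^{10\delta}|z|+|\ell(z)|\big)J_j',
\end{equation}
where $J_j'$ is the expansion along that ray.

Put $\varsigma=h^{1/2+\delta}$ and
\[
F_{B,i}=\chi(\hat\ell/\varsigma-i)\,\T_Bu .
\]
Only the indices with $|i\varsigma|\le CR$ matter. The observables $\hat\ell$ and $\theta$ are a Fourier pair. We apply Theorem \ref{fup} to $F_{B,i}$, with values in $L^2(dk)$ and with $4^n\asymp h^{-\delta}$. We choose the units so that it concerns
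\begin{itemize}
\item $\ell$-intervals with lengths between $h^{1/2+3\delta}$ and $h^{1/2+2\delta}$;
\item $\theta$-intervals with lengths between $h^{1/2-2\delta}$ and $h^{1/2-3\delta}$.
\end{itemize}
Intervals further than $CR$ from the centre have negligible mass, and we declare them bad.

The $\ell$-intervals parametrize a fan $\Gamma^+$ through the central ray. The $\theta$-intervals parametrize the fan $\Gamma^-$ of \emph{reversed} rays whose lines pass through the point at distance $t$ ahead with transverse position $i\varsigma$. On these lines $\ell=i\varsigma+O(R^2)$. Openness is defined using $V$ for $\Gamma^+$, and using the reversal of $V$ for $\Gamma^-$.

\emph{The holes of the open intervals are nearly empty.} We show that for each fixed $\nu$,
\begin{equation}\label{holes}
\sum_{B,i}\ \sum_{I\ \nu\text{-open}}\m_{B,i}(H(I))=o(L),
\end{equation}
where $\m_{B,i}$ is the relevant spectral measure of $F_{B,i}$.

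Put $r_+=h^{1/2+4\delta}$ and $r_-=h^{1/2-3\delta/2}$. For $x\in r_\pm\mathbb Z$, define
\begin{align*}
Q^+_{B,i,x}&=\chi((\hat\ell-x)/r_+)\,\chi(\hat\ell/\varsigma-i)\,\T_B,\\
Q^-_{B,i,x}&=\chi((\theta-x)/r_-)\,\chi(\hat\ell/\varsigma-i)\,\T_B .
\end{align*}
For each sign, $\sum Q^*Q\le1$. Moreover, $\m_{B,i}(H)\le\sum_{x\in3H}\|Q^\pm_{B,i,x}u\|^2$ for each hole $H$. Suppose that $x\in3H$, and let $N$ be the index in \eqref{open}. Then $N\le CL$.

By (R1)--(R3), the range of $(Q^+)^*$ is carried by $|z|\le CR$, $|\ell-x|\le h^{-2\epsilon}r_+$. By \eqref{parallel}, it satisfies the hypothesis on the carrier in Proposition \ref{shadow}, for the ray $\Gamma^+(x)$ and the radii $CR$ and $h^{-3\epsilon}r_+$. In \eqref{cond}, the terms with $j<n_B$ are at most $h^{10\delta}$, by regularity. For the other terms we have $R\le r_+J_j$, so by \eqref{open} they are at most
\[
C_\nu h^{-3\epsilon}r_+/|H|\le C_\nu h^{\delta-3\epsilon}.
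\]
So Proposition \ref{shadow} applies.

The range of $(Q^-)^*$ is carried by the tube of radius $Cr_-$ about the reversal of $\Gamma^-(x)$, because $\varsigma$ and $h^{1-\epsilon}/\varsigma$ are both smaller than $r_-$. Here Proposition \ref{shadow} applies backwards in time, with both radii equal to $h^{-\epsilon}r_-$. Indeed, the terms of \eqref{cond} are at most $C_\nu h^{\delta/2-\epsilon}$.

In both cases, there is a time interval of length $d$, on segment $N$, during which
\[
AU(\pm t)Q^*=U(\pm t)Q^*+O(h^\infty).
\]
For a given $t$, let $\mathcal G_t$ be the set of indices $(B,i,x)$ obtained in this way. Taking adjoints and using \eqref{stationary},
\[
\sum_{\mathcal G_t}\|Qu\|^2\le2\|AU(\pm t)u\|^2+O(h^\infty)=o(1).
\]
For given $x$ and $N$, \eqref{open} determines $|H|$ up to a factor $\nu^{-2}$. So at most $C_\nu$ intervals $I$ share the same $x$ and $N$. Integrating over $0\le t\le CL$ proves \eqref{holes}.

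\emph{Proof of \eqref{regular}.} Suppose that $\sum\|F_{B,i}\|^2\ge\mu>0$ along a subsequence. Note that $n\asymp\delta L$. Fix an integer $K\ge32/\mu$, and put $\nu_1=1/4$. Given $\nu_q$, choose $\eta_q$ with $2C_{\nu_q}\eta_qL\le n\mu/4$, where $C_\nu$ is the constant of Theorem \ref{fup}. Then take $\nu_{q+1}<\nu_q$ from Proposition \ref{porous}, with $\eta=\eta_q$.

For $q\le K$, assign holes as follows.
\begin{itemize}
\item A $\nu_q$-open interval receives the hole in its definition.
\item An interval that is not $\nu_{q+1}$-open receives its lightest quarter.
\item The remaining intervals are bad.
\end{itemize}
Apart from the intervals of negligible mass, the bad families for different $q$ are disjoint. All the intervals together have mass at most $2n$. So for some $q\le K$, the bad mass is at most $2n/K+o(1)$.

Sum Theorem \ref{fup} over $B$ and $i$. Using \eqref{holes} and Proposition \ref{porous}, we get
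\[
n\mu\le8n/K+n\mu/4+o(L)\le n\mu/2+o(L).
\]
This is a contradiction, and \eqref{regular} follows.

\subsection{The irregular cells}
The same argument applies with time reversed. Let $\mathcal B$ be the set of cells that are irregular in both directions of time. Then for small $h$,
\begin{equation}\label{irr}
\sum_{B\in\mathcal B}\|\T_Bu\|^2\ge0.8 .
\end{equation}

We claim that $\#\mathcal B\le h^{-C\delta}$, with $C$ independent of $\delta$. Let $B\in\mathcal B$. By Lemma \ref{count}, its central line is within $h^{1/2-C\delta}$ of a line whose ray has a tangency within $C\delta L$ steps in the future. Likewise, it is that close to a line with such a tangency in the past.

The rays which leave a scatterer tangentially form finitely many dispersing fronts, and each front splits into at most $C$ fronts per step. So in each disc, the lines with a past tangency lie on at most $h^{-C\delta}$ curves with $dp/d\theta\asymp1$. By time reversal, those with a future tangency lie on at most $h^{-C\delta}$ curves with $-dp/d\theta\asymp1$. The $h^{1/2-C\delta}$ neighbourhoods of two curves of opposite kinds meet in a set of diameter $O(h^{1/2-C\delta})$. Such a set contains at most $h^{-C'\delta}$ central lines. This proves the claim.

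Put $G=\sum_{B\in\mathcal B}\T_B^*\T_B$, so that $0\le G\le1$. By \eqref{irr},
\[
\|u-Gu\|^2\le\langle(1-G)u,u\rangle\le0.2 .
\]
The function $Gu$ is a sum of $\#\mathcal B$ functions to which Theorem \ref{disp} applies. With $T=c_1L$, \eqref{stationary} gives
\[
1-o(1)=|\langle U(T)u,u\rangle|\le2\sqrt{0.2}+|\langle U(T)Gu,Gu\rangle|\le0.9+h^{c_2-2C\delta}.
\]
For small $\delta$ this is a contradiction. The estimate of the Main Theorem is proved. Applied to eigenfunctions, with $A$ microlocalized in a given open set, it gives the statement on semiclassical measures. \qed

\section{Applications: Control and Resolvent Estimates}\label{app}
Take $A$ to be multiplication by a cutoff supported in $\mathcal U$. For large $\lambda$, the Main Theorem gives
\begin{equation}\label{ctrl}
\|u\|\le C\|u\|_{L^2(\mathcal U)}+C\frac{\log\lambda}{\lambda}\|(\Delta+\lambda^2)u\| .
\end{equation}
This proves \eqref{eig} for large eigenvalues. The finitely many remaining eigenspaces are covered by unique continuation.

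\subsection{The Schr\"odinger equation}
We follow \cite{BZ,Ji}. Let $u_0$ be spectrally supported in $-\Delta\ge\Lambda$, and let $\zeta\in C_c^\infty(0,T)$. Take the Fourier transform in time of $\zeta(t)e^{it\Delta}u_0$. At spectral parameters above $\Lambda/2$ apply \eqref{ctrl}, and at the others apply the spectral theorem. Plancherel's theorem gives
\[
\|u_0\|^2\le C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\mathcal U)}\,dt+o(1)\|u_0\|^2\qquad(\Lambda\to\infty).
\]
Fix $\Lambda$ large. The finite-dimensional space of lower frequencies is added by the usual compactness and uniqueness argument \cite{BZ}, using \eqref{eig}. This proves \eqref{obs}.

\subsection{Convex obstacles}
Let $u=R(\lambda)f$ and $h=1/\lambda$, where $f$ and the obstacles lie in a fixed disc. Let $\chi$ be a cutoff equal to $1$ on a larger disc, with $\nabla\chi$ supported in an annulus $\mathcal A$.

Take a finite horizon array of small discs, on a torus much larger than $\operatorname{supp}\chi$. Remove the discs near $\operatorname{supp}\chi$, and put the given obstacles in their place. The horizon remains finite. The Main Theorem, with $A$ supported away from $\operatorname{supp}\chi$, gives
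\[
\|\chi u\|\le CL\big(h\|f\|+\|u\|_{H^1_h(\mathcal A)}\big).
\]

For an outgoing solution, the $H_h^1$ norm on a circle is controlled by the flux through it, up to an exponentially small multiple of the norm on a smaller circle \cite[Proposition 2.2]{Bu1}. By Green's formula, the flux is at most $|\langle f,u\rangle|$. Hence
\[
\|u\|_{H^1_h(\mathcal A)}^2\le Ch\|f\|\,\|\chi u\|+O(h^\infty)\big(\|\chi u\|^2+\|f\|^2\big).
\]
Together these give $\|\chi u\|\le ChL^2\|f\|$, which is \eqref{res}.

\end{document}
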